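\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title[Failure of weak--strong uniqueness for Vlasov--Poisson]
{Failure of weak--strong uniqueness and entropy production for the Vlasov--Poisson system}
\author{Claude}
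\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that weak--strong uniqueness fails for the unforced Vlasov--Poisson system on the three-dimensional torus, with either sign of the interaction. Every smooth compactly supported datum with positive spatial density gives rise to infinitely many nonnegative distributional solutions. They have bounded velocities, belong to $C_tL^p_{x,v}$ for all $p<9/8$, conserve mass, momentum and energy, and produce entropy. More generally, a smooth solution of the system with an arbitrary conservative source is a strong limit of weak solutions without source. The proof turns the remapping step of multi-fluid schemes into a convex integration method.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context}
The Vlasov--Poisson system describes a plasma or a stellar system in which collisions are neglected. In dimension three it has global weak solutions \cite{Arsenev} and, for smooth localized data, global classical solutions \cite{Pfaffelmoser,LP,BR}. A classical solution is constant along a measure preserving flow, so its entropy does not change. This paper is concerned with the following question. \emph{Must a nonnegative weak solution of finite energy, issued from a smooth datum, be the classical solution? Must it at least conserve entropy?}

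In dimension one the answer is positive, even for measures, by the weak--strong estimate of Hauray \cite{Hauray}. In dimension three the available results make a further assumption on the weak solution. One may ask that its spatial density be bounded, or almost so \cite{Loeper,Miot,HM,CISS}. One may also ask that it be renormalized, meaning that the chain rule applies to it, which is the property behind the $L^1$ weak--strong estimate of \cite{LS}. Bounded solutions and renormalized solutions are known to be transported by a flow \cite{DL,ACF}. For the related Vlasov--Maxwell system, Eyink \cite{Eyink} has proposed that weak solutions which produce entropy describe nearly collisionless turbulence, and Bardos, Besse and Nguyen \cite{BBN} have given regularity conditions of Onsager type which exclude this anomaly.

The known examples of non-uniqueness are of a different nature. In dimension one they involve measure data \cite{MMZ} or a forcing term \cite{Iacobelli}. For the Vlasov--Navier--Stokes system, the solutions of \cite{Li} have a bounded, renormalized kinetic part. The closest result is due to Huang, Wu and Xiong \cite{HWX}, and answers a question recorded in \cite{Nguyen}. They construct in $\R^3$ two Lagrangian solutions with the same bounded datum, whose velocity tail decays slowly enough. They also prove uniqueness among finite-energy renormalized solutions when the tail decays faster, in particular when the datum has compact support. To our knowledge, no solution of the unforced system was known to leave a classical solution or to change its entropy.

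\subsection{The multi-fluid construction}
We answer both parts of the question in the negative, on $\T^3$, for \emph{every} smooth compactly supported datum whose spatial density is positive. This follows from an approximation theorem. Call \emph{subsolution} a smooth solution of the system with a source which, like a collision operator, conserves mass, momentum and energy at each point. We show that any subsolution with positive density is a strong limit of weak solutions without source, with the same initial and final states.

Our starting point is the scheme of Badsi, Crouseilles and Han-Kwan \cite{BCH}, which builds on the multiphasic formulation \cite{BEH}. There, a distribution function is replaced by a sum of monokinetic fluids, which follow the exact dynamics for a short time and are then \emph{remapped} onto a velocity grid. Remapping is a large perturbation in $L^1$. However, it moves no charge, and its cost in a weak norm is only the size of the grid.

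In \cite{BCH} the fluids are remapped before they focus. Here we choose them so that they do focus, at the nodes of a space-time grid, and we remap them afterwards. While it passes through its focus, a fluid is very dense and its own field redistributes its velocities. At leading order this redistribution is governed by the Landau kernel, and it can be prescribed freely, up to the five conservation laws. The fluids can therefore do the work of the source. Two new errors appear.
\begin{itemize}
\item The \emph{remapping error} comes from creating and removing the fluids. It is small in a weak norm in velocity.
\item The \emph{interaction error} comes from the forces between distinct fluids, and between the fluids and the background. It is small because the fluids live for a short time.
\end{itemize}
After a small correction, the sum of these errors is again a conservative source, and we repeat the procedure. The point is that the force needed to cancel a source is controlled by the same weak norm in which remapping is cheap.

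This iteration is a form of convex integration \cite{DLS}. Concentrated perturbations were used for linear transport equations in \cite{MS}, and for their positive solutions in \cite{BCDL}. The idea of taking concentrated exact solutions as building blocks comes from the work of Bru\`e, Colombo and Kumar on the planar Euler equations \cite{BCK}. In our case the field has no degree of freedom of its own: it does not depend on $v$ and it is determined by $f$.

We do not claim that the exponent $9/8$ is optimal. Weak--strong uniqueness holds in our class when $f\in L^\infty_tL^2_{x,v}$, and the range $9/8\le p<2$ remains open. We do not treat data with vacuum.

\subsection{Organization of the paper}
Weak solutions, subsolutions and the weak norm are defined in Section~\ref{sec:VP}. Section~\ref{sec:focus} describes the focusing solutions, and Section~\ref{sec:corr} the correction which restores the conservation laws. In Section~\ref{sec:scheme} we define the multi-fluid perturbation, estimate the two errors and state the main result, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:example} applies it to two streams. The decay estimates for focusing solutions are proved in the appendix.

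\section{The Vlasov--Poisson system}\label{sec:VP}
Let $\T^3=(\R/\Z)^3$, $T>0$ and $Q=(0,T)\times\T^3$. The system reads
\begin{equation}\label{VP}
\cV(f):=\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad
E_f=\sigma\nabla\Delta^{-1}\rho_f,\qquad \rho_f=\int_{\R^3}f\dd v .
\end{equation}
Here $\sigma=1$ for a plasma and $\sigma=-1$ for gravitation. The operator $\Delta^{-1}$ annihilates constants, which accounts for the neutralizing background. The kernel of $\nabla\Delta^{-1}$ differs from
\[
K(x)=\frac{x}{4\pi|x|^3}
\]
by a function which is smooth near $[-\frac12,\frac12]^3$. The mass, momentum, energy and $H$-functional (the opposite of the entropy) are
\[
\iint f,\qquad \iint vf,\qquad \iint\frac{|v|^2}2f+\frac\sigma2\int|E_f|^2,\qquad \cH(f)=\iint f\log f .
\]
All four are conserved by classical solutions.

Throughout the paper $B$ is an open ball containing all the velocities, and $C_B$ denotes constants depending only on $B$. A \emph{moment} of $g$ is a quantity $\la\phi,g\ra=\int\phi(v)g\dd v$, where $\phi$ is a polynomial.

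\begin{definition}[Weak solution]
A weak solution of \eqref{VP} is a nonnegative function $f\in C([0,T];L^1(\T^3\times\R^3))$, vanishing for $v\notin B$, such that $E_f\in C([0,T];L^2(\T^3))$, $E_ff\in L^1(Q\times B)$ and
\begin{equation}\label{weak}
\int_{Q\times B}f\,(\partial_t\varphi+v\cdot\nabla_x\varphi+E_f\cdot\nabla_v\varphi)
=\iint f(T)\varphi(T)-\iint f(0)\varphi(0)
\end{equation}
for every $\varphi\in C^1([0,T]\times\T^3\times\R^3)$.
\end{definition}

If in addition $f\in L^\infty_tL^2_{x,v}$, then $E_f\in L^\infty_tH^1_x$ and $f$ is renormalized by \cite{DL}. For a bounded datum, $f$ and $\rho_f$ are then bounded, and Loeper's argument \cite{Loeper} gives uniqueness. The solutions constructed below are thus necessarily unbounded.

\begin{definition}[Subsolution]
A subsolution is a nonnegative function $f\in C_c^\infty([0,T]\times\T^3\times B)$ such that $\rho_f>0$ on $[0,T]\times\T^3$ and whose \emph{defect} $S=\cV(f)$ satisfies, at every $(t,x)$,
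\begin{equation}\label{five}
\la1,S\ra=0,\qquad\la v,S\ra=0,\qquad\la|v|^2,S\ra=0 .
\end{equation}
\end{definition}

Subsolutions conserve mass, momentum and energy, since the usual computation uses only \eqref{five}. We measure defects by
\[
|S|_\star=\sup\Big\{\int_BS\varphi\dd v:\ \|\varphi\|_{L^6(B)}+\|\nabla\varphi\|_{L^6(B)}\le1\Big\},\qquad
\|S\|_\star=\int_Q|S(t,x,\cdot)|_\star\dd t\dd x .
\]
This norm plays the part of the Wasserstein distance in \cite{BCH}.

\begin{lemma}[The weak norm]\label{lem:norm}
\begin{enumerate}
\item For $S\in L^1(B)$ and $R\in C^1_c(B;\R^3)$, we have $|S|_\star\le C_B\|S\|_{L^1}$ and $|\dv R|_\star\le\|R\|_{L^{6/5}}$.
\item If $S\in C_c^\infty(B)$ has zero mean, then $S=\dv R$ for some $R\in C_c^\infty(B;\R^3)$ with $\|R\|_{L^{6/5}}\le C_B|S|_\star$.
\item If $(S_h)$ is bounded in $L^1(Q\times B)$ and each moment of $S_h$ tends to $0$ in $L^1(Q)$, then $\|S_h\|_\star\to0$.
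\end{enumerate}
\end{lemma}

\begin{proof}
The unit ball of $W^{1,6}(B)$ is relatively compact in $C(\overline B)$. Together with an integration by parts, this gives (1). It also shows that, for any $\delta>0$, this ball is covered by finitely many balls of $C(\overline B)$ of radius $\delta$ centered at polynomials, whence (3).

For (2), Bogovskii's formula gives $R_0\in C_c^\infty(B;\R^3)$ with $\dv R_0=S$. The fields in $L^6(B)$ which annihilate all divergence-free test fields are the gradients of functions in $W^{1,6}(B)$; see \cite[Chapter III]{Galdi} for both facts. By the Hahn--Banach theorem, the $L^{6/5}$ distance from $R_0$ to the divergence-free test fields is $\sup\{\int S\varphi:\|\nabla\varphi\|_{L^6}\le1\}$. By Poincar\'e's inequality this is at most $C_B|S|_\star$.
\end{proof}

\section{Focusing solutions}\label{sec:focus}

\subsection{Existence and asymptotics}
The building blocks are small solutions of the system in the whole space,
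\begin{equation}\label{VPR}
\partial_tF+v\cdot\nabla_xF+\cE\cdot\nabla_vF=0,\qquad\cE=\sigma K*\rho_F,\qquad F(0)=\vartheta G,
\end{equation}
considered for all $t\in\R$. Seen from far away, such a solution is a monokinetic fluid with velocity $x/t$, which collapses to the origin and expands again.

For $w\neq0$, let $\Pi_w$ be the orthogonal projection onto $w^\perp$. A direct computation gives
\begin{equation}\label{line}
\int_\R K(z+tw)\dd t=\frac{\Pi_wz}{2\pi|w||\Pi_wz|^2},\qquad
\int_\R|K(z+tw)|\dd t=\frac1{4|w||\Pi_wz|}.
\end{equation}
With $z=x-x_*$ and $w=v-v_*$, we define the \emph{impulse} and the \emph{cost} of $G$ by
\begin{align*}
P_G(v)&=\frac\sigma{2\pi}\int\frac{\Pi_wz}{|w||\Pi_wz|^2}\,G(x,v)G(x_*,v_*)\dd x\dd x_*\dd v_*,\\
\cC(G)&=\int\frac{G(x,v)G(x_*,v_*)}{|w||\Pi_wz|}\dd x\dd x_*\dd v\dd v_* .
\end{align*}

\begin{proposition}[Focusing solution]\label{prop:focus}
Let $G\in C_c^\infty(\R^3\times B)$ be nonnegative and let $k\ge5$. For $\vartheta>0$ small enough, the smooth solution of \eqref{VPR} has the following properties. We write $d=1+|t|+|x|$, and $\phi$ is any polynomial. The constants may depend on $G$, $k$, $\phi$, but not on $\vartheta$.
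\begin{enumerate}
\item We have $0\le F\le C\vartheta$. On the support of $F$, $|x|\le C(1+|t|)$ and $v$ stays in a fixed compact subset of $B$.
\item For $l=0,1$, we have $|\nabla_{t,x}^l\la\phi,F\ra|\le C\vartheta d^{-3-l}$ and $|\nabla_{t,x}^l\cE|\le C\vartheta d^{-2-l}$.
\item There are $g_\pm\in C_c^k(B)$ such that, for $\pm t\ge1$ and $l=0,1,2$,
\[
\Big|\nabla_{t,x}^l\Big(\la\phi,F\ra-|t|^{-3}(\phi g_\pm)(x/t)\Big)\Big|\le C|t|^{-\frac{15}4-l}.
\]
\item The function $g_--g_+$ satisfies \eqref{five}, and $\vartheta^{-2}(g_--g_+)\to\dv P_G$ uniformly as $\vartheta\to0$. Moreover $\|\cE F\|_{L^1(\R^7)}\le\vartheta^2\cC(G)$.
\end{enumerate}
\end{proposition}

This belongs to the small data theory initiated by Bardos and Degond \cite{BD}. Since we need this precise form, we give a proof in the appendix, along the lines of \cite{IPWW}.

\subsection{Prescribing the exchange of momentum}
Any conservative defect can be written with two impulses, at a cost controlled by its weak norm.

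\begin{proposition}[Decomposition of a defect]\label{prop:dec}
Let $S\in C_c^\infty(B)$ satisfy \eqref{five}. There are nonnegative $G^1,G^2\in C_c^\infty(\R^3\times B)$ such that
\[
\dv(P_{G^1}+P_{G^2})=-S,\qquad\cC(G^1)+\cC(G^2)\le C_B|S|_\star .
\]
\end{proposition}

\begin{proof}
We may assume $S\ne0$. Let $R$ be given by Lemma~\ref{lem:norm}(2). By \eqref{five},
\begin{equation}\label{orth}
\int R\dd v=0,\qquad\int v\cdot R\dd v=0 .
\end{equation}

Fix a smooth radial probability density $\psi$ supported in the unit ball, and consider
\[
G(x,v)=\psi(x)\big(\mu(v)+x\cdot\eta(v)\big).
\]
The kernel defining $P_G$ is odd in $z$, so only the terms of $G(x,v)G(x_*,v_*)$ which are linear in $\eta$ contribute. Write $\psi_*=\psi(x_*)$. Exchanging $x$ and $x_*$, and then using rotation invariance, we find
\[
\iint\frac{\Pi_wz\otimes x}{|\Pi_wz|^2}\psi\psi_*
=-\iint\frac{\Pi_wz\otimes x_*}{|\Pi_wz|^2}\psi\psi_*
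=\frac12\iint\frac{\Pi_wz\otimes z}{|\Pi_wz|^2}\psi\psi_*=\frac14\Pi_w .
\]
Hence, with the Landau kernel $\mathsf a(w)=\Pi_w/|w|$,
\begin{equation}\label{landau}
P_G=\frac\sigma{8\pi}L(\mu,\eta),\qquad L(\mu,\eta):=(\mathsf a*\mu)\,\eta-\mu\,(\mathsf a*\eta).
\end{equation}

Fix a nonnegative $\omega\in C_c^\infty(B)$ such that $\{\omega>0\}$ is a ball. The matrix $\mathsf a*\omega$ is smooth and positive definite, and $\eta\mapsto\omega\,(\mathsf a*\eta)$ is compact on $L^{6/5}(B)$. Thus $L(\omega,\cdot)$ is a Fredholm operator on this space. An element $\xi\in L^6(B)$ of the kernel of its adjoint solves
\begin{equation}\label{adj}
(\mathsf a*\omega)\,\xi=\mathsf a*(\omega\xi),
\end{equation}
and is therefore continuous. Testing \eqref{adj} against $\omega\xi$ and symmetrizing, we get
\[
\iint\frac{|\Pi_w(\xi(v)-\xi(v_*))|^2}{|w|}\,\omega(v)\omega(v_*)\dd v\dd v_*=0 .
\]
So $\xi(v)-\xi(v_*)$ is a multiple of $v-v_*$ on $\{\omega>0\}$. The factor is the same for the three sides of a nondegenerate triangle, and hence $\xi=c+c'v$ on this ball, with $c\in\R^3$ and $c'\in\R$. The field $\xi-c-c'v$ solves \eqref{adj} with a vanishing right-hand side, so it is zero on $B$.

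By \eqref{orth}, we can therefore solve
\[
L(\omega,\eta)=-8\pi\sigma R,\qquad\|\eta\|_{L^{6/5}}\le C_B|S|_\star .
\]
The formula $\eta=(\mathsf a*\omega)^{-1}(\omega\,(\mathsf a*\eta)-8\pi\sigma R)$ shows that $\eta$ has compact support in $B$. It also shows that $\eta$ is smooth, because $\mathsf a$ and $\nabla\mathsf a$ are locally integrable.

Put $\lambda=|S|_\star^{1/2}$ and choose $m\in C_c^\infty(B)$ with $m\ge|\eta|/\lambda$ and $\|m\|_{L^{6/5}}\le C_B\lambda$. The functions
\[
G^1=\psi\,(\lambda\omega+m+x\cdot\eta/\lambda),\qquad G^2=\psi\,(m-x\cdot\eta/\lambda)
\]
are nonnegative. Since $L$ is bilinear, \eqref{landau} gives $P_{G^1}+P_{G^2}=-R$. Both functions are bounded by $\psi\,(\lambda\omega+2m)$, and $\iint\psi\psi_*/|\Pi_wz|$ is a finite constant. The Hardy--Littlewood--Sobolev inequality then bounds their costs by $C\|\lambda\omega+2m\|_{L^{6/5}}^2\le C_B|S|_\star$.
\end{proof}

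\section{Restoring the conservation laws}\label{sec:corr}
A perturbation of a subsolution has no reason to satisfy \eqref{five}. We repair this without changing the field. We use the operator $\mathcal R$ of \cite{DLS}. It maps a vector field $w$ on $\T^3$ to a symmetric trace-free matrix field with $\dv\mathcal Rw=w-\int w$. Like $\nabla\Delta^{-1}$, it annihilates constants and is a Fourier multiplier with a smooth symbol, homogeneous of degree $-1$. Both operators thus have kernels bounded by $C|x|^{-2}$, and map $L^2$ to $H^1$.

Let $f$ be a subsolution. Since $\rho_f>0$, the Gram matrix of the thirteen polynomials $1$, $v_a$, $v_av_b$ ($a\le b$), $v_a|v|^2/2$ for the measure $f(t,x,v)\dd v$ is invertible. Its inverse is smooth on $[0,T]\times\T^3$. Any prescribed values $M(t,x)\in\R^{13}$ of the corresponding moments are therefore attained by a function
\begin{equation}\label{lift}
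\theta_c=f(t,x,v)\,M(t,x)\cdot\Phi(t,x,v),
\end{equation}
where $\Phi$ is smooth, polynomial in $v$, and depends only on $f$.

\begin{proposition}[Corrector]\label{prop:corr}
Let $J\subset(0,T)$ be a compact interval, and let $\theta\in C_c^\infty(Q\times B)$ vanish for $t\notin J$. Set $E=E_{f+\theta}$, and let $n_0,n_1,n_2$ be the moments of $\cV(f+\theta)$ against $1$, $v$, $|v|^2/2$. Define
\begin{gather*}
\rho_c=-\int_0^t\!\!\int_{\T^3}n_0,\qquad
j_c=-\nabla\Delta^{-1}n_0-\int_0^t\!\!\int_{\T^3}n_1,\qquad
\kappa=\int_0^t\!\!\int_{\T^3}(j_c\cdot E-n_2),\\
\Sigma=\mathcal R\big(\rho_cE-n_1+\nabla\Delta^{-1}\partial_tn_0\big),\qquad
\Gamma=\nabla\Delta^{-1}(j_c\cdot E-n_2).
\end{gather*}
Let $\theta_c$ be the function \eqref{lift} whose moments against $1$, $v$, $v\otimes v$, $v|v|^2/2$ are $\rho_c$, $j_c$, $\Sigma+\frac23\kappa\,\mathrm{Id}$, $\Gamma$. Then $f'=f+\theta+\theta_c$ has the field $E$, its defect satisfies \eqref{five}, and $\theta_c=0$ for $t\notin J$.
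\end{proposition}

\begin{proof}
The field is unchanged because $\rho_c$ does not depend on $x$. Since $\kappa$ does not depend on $x$ either, the conditions \eqref{five} for $f'$ are
\[
\partial_t\rho_c+\dv j_c=-n_0,\qquad
\partial_tj_c+\dv\Sigma-\rho_cE=-n_1,\qquad
\partial_t\kappa+\dv\Gamma-j_c\cdot E=-n_2 .
\]
They follow from the definitions and from $\int E\dd x=0$.

For $t\notin J$ we have $n_0=n_1=n_2=0$. In particular $\theta_c$ vanishes before $J$. So $f'$ and $f$ have the same mass, momentum and energy at all times. After $J$, the quantities $\rho_c$, $j_c$, $\kappa$ are constant in $x$ and equal the differences of these invariants. They are thus zero, and then so are $\Sigma$ and $\Gamma$.
\end{proof}

\section{The multi-fluid perturbation}\label{sec:scheme}
In the next two subsections we fix a subsolution $f$ with defect $S$, a number $\delta>0$, and exponents $1<p<9/8$ and $4/3<q<3/2$. We also fix $\nu\in(0,1/6)$ and an integer $k$ such that
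\begin{equation}\label{nu}
\nu(4p-3)<9-8p,\qquad\nu(k-2)>2 .
\end{equation}

\subsection{Approximation of the defect}
Take a fine partition of unity on a large compact subset of $Q$, and freeze $S$ at one point of each piece. This gives finitely many nonnegative $a_\alpha\in C_c^\infty(Q)$, and functions $S_\alpha\in C_c^\infty(B)$ satisfying \eqref{five}, with
\[
\Big\|S-\sum_\alpha a_\alpha S_\alpha\Big\|_{L^1}\le\delta,\qquad
\sum_\alpha|S_\alpha|_\star\int_Qa_\alpha\le\|S\|_\star+\delta .
\]
We apply Proposition~\ref{prop:dec} to each $S_\alpha$, list each $a_\alpha$ twice, and relabel. We obtain pairs $(a_\alpha,G_\alpha)$, $1\le\alpha\le A$, such that
\begin{equation}\label{cost}
\Big\|S+\sum_\alpha a_\alpha\dv P_{G_\alpha}\Big\|_{L^1}\le\delta,\qquad
\sum_\alpha\cC(G_\alpha)\int_Qa_\alpha\le C_B(\|S\|_\star+\delta).
\end{equation}
We fix a compact interval $J\subset(0,T)$ whose interior contains the time supports of the $a_\alpha$.

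Let $F^\alpha$, $\cE^\alpha$, $g_\pm^\alpha$ be given by Proposition~\ref{prop:focus} for the datum $\vartheta G_\alpha$, and set
\[
\overline D=\vartheta^{-2}\sum_\alpha a_\alpha\,(g_-^\alpha-g_+^\alpha).
\]
This function satisfies \eqref{five}. For $\vartheta$ small enough,
\begin{equation}\label{Dbar}
\|S+\overline D\|_{L^1(Q\times B)}\le2\delta .
\end{equation}

The last parameter is a grid size $h$, the inverse of an integer. It tends to zero with $\vartheta$ fixed, and $o(1)$ refers to this limit, uniformly in $(t,x)$. Constants $C$ may depend on everything except $h$. Constants $C_0$ depend neither on $h$ nor on $\vartheta$. All estimates hold for $h$ small enough, depending on $\vartheta$.

\subsection{Remapping}
A \emph{node} is a triple $j=(\alpha,t_j,x_j)$ with
\[
t_j\in h(\Z+\alpha/A),\qquad x_j\in h\Z^3/\Z^3,\qquad a_\alpha(t_j,x_j)>0 .
\]
To each node we attach a fluid which focuses at $(t_j,x_j)$. Its size $r_j$ at the focus and its half lifetime $\tau$ are
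\[
r_j=h^4\vartheta^{-2}a_\alpha(t_j,x_j)\le Ch^4,\qquad\tau=h^{1-\nu}.
\]
Fix $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. With $s=t-t_j$, $|s|\le\tau$, we set
\begin{equation}\label{Fj}
F_j=\frac1{r_j^2}F^\alpha\Big(\frac s{r_j},\frac{x-x_j-y_j(s)}{r_j},v-\dot y_j(s)\Big),\qquad
y_j(s)=\frac{s^2}2\Big(b_j+b_j'\,\chi\Big(\frac{As}h\Big)\Big),
\end{equation}
where the vectors $b_j,b_j'$ are chosen below. The support of $F_j$ lies within $C\tau$ of $x_j$, so $F_j$ can be viewed both on $\R^3$ and on $\T^3$. Let $E_j$ be its field in $\R^3$ and $\widetilde E_j$ its periodic field. By scaling and change of frame,
\begin{equation}\label{eqFj}
\partial_tF_j+v\cdot\nabla_xF_j+(E_j+\ddot y_j)\cdot\nabla_vF_j=0 .
\end{equation}

\begin{definition}[Multi-fluid perturbation]
With $\chi_j(t)=\chi((t-t_j)/\tau)$, the perturbation and its field are
\[
\theta=\sum_j\chi_jF_j\ge0,\qquad e=\sum_j\chi_j\widetilde E_j .
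\]
\end{definition}

We make each fluid fall freely at the moment when it is densest, by taking
\begin{equation}\label{fall}
b_j=E_f(t_j,x_j),\qquad b_j'=\sum_{i\ne j}\chi_i(t_j)\widetilde E_i(t_j,x_j).
\end{equation}
This definition is not circular. Indeed $t_j-t_i\in(h/A)\Z$ and $s^2\chi(As/h)$ vanishes on this set, so $\widetilde E_i(t_j,\cdot)$ does not depend on $b_i'$.

We now collect the basic bounds. Put
\[
d_j=r_j+|t-t_j|+|x-x_j|,\qquad U_j=\{(t,x):|t-t_j|+|x-x_j|<h/(4A)\}.
\]
The sets $U_j$, which we call \emph{cores}, are disjoint. Let $\sum'$ denote the sum over the nodes with $|t-t_j|\le\tau$ and $(t,x)\notin U_j$. Comparison with integrals gives
\begin{equation}\label{sums}
{\sum}'h^4d_j^{-2}\le C\tau,\qquad{\sum}'h^4d_j^{-3}\le C\tau|\log h|,\qquad{\sum}'h^4d_j^{-4}\le C|\log h| .
\end{equation}
The mass of $F_j$ is at most $C_0\vartheta r_j$. By the continuity equation, $\widetilde E_j-E_j$ is then bounded by $C_0\vartheta r_j$ in $C^1_{t,x}$, on the unit cube centered at $x_j$. If $|b_j'|\le1$, Proposition~\ref{prop:focus} yields, for $l=0,1$,
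\begin{equation}\label{bounds}
F_j\le Cr_j^{-2},\qquad
|\nabla^l_{t,x}\la\phi,F_j\ra|\le\frac{C_0\vartheta r_j}{d_j^{3+l}},\qquad
|\nabla^l_{t,x}E_j|+|\nabla^l_{t,x}\widetilde E_j|\le\frac{C_0\vartheta r_j}{d_j^{2+l}},
\end{equation}
and $|x-x_j|\le C(r_j+|t-t_j|)$ on the support of $F_j$. Using these bounds first with all $b_i'=0$, we see from \eqref{fall} and \eqref{sums} that $|b_j'|\le C\tau$. So they hold for the choice \eqref{fall}. Since $|\dot y_j|\le C\tau$, the function $\theta$ belongs to $C_c^\infty(Q\times B)$. It vanishes for $t\notin J$.

By \eqref{eqFj},
\begin{equation}\label{newdefect}
\cV(f+\theta)=S+D+\dv_v\cF,
\end{equation}
where
\[
D=\sum_j\dot\chi_jF_j,\qquad
\cF=ef+\sum_jW_j\chi_jF_j,\qquad W_j=E_f+e-E_j-\ddot y_j .
\]

At a given $(t,x)$, the term $D$ is nearly a sum of Dirac masses at the velocities $(x-x_j)/(t-t_j)$, which form grids of size about $h/\tau$. The next lemma says that $D$ is a remapping of $\overline D$ onto these grids.

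\begin{lemma}[Remapping error]\label{lem:remap}
Every moment of $D-\overline D$ tends to $0$ in $C^2(\overline Q)$, and $\|D-\overline D\|_\star\to0$.
\end{lemma}

\begin{proof}
On the support of $\dot\chi_j$ we have $\tau/2\le|s|\le\tau$ and $y_j=b_js^2/2$. In $\la\phi,D\ra$, we replace the moments of $F^\alpha$ by their asymptotic values from Proposition~\ref{prop:focus}(3). At most $C(\tau/h)^4$ nodes contribute at each point. The resulting error in $C^2$ is at most
\[
C\Big(\frac\tau h\Big)^4\tau^{-3}\max_jr_j^{-2}\Big(\frac{r_j}\tau\Big)^{15/4}\le Ch^3\tau^{-11/4}\le Ch^{1/4}.
\]
For each $\alpha$, we are left with the Riemann sum $h^4\sum_j\Psi(t,x;t_j,x_j)$, where
\[
\Psi(t,x;t',x')=\frac{a_\alpha(t',x')}{\vartheta^2}\,\frac{\chi'(s/\tau)}{\tau|s|^3}\,\phi(w+sb)\,g_\pm^\alpha(w).
\]
Here $s=t-t'$, $\pm$ is the sign of $s$, $b=E_f(t',x')$ and $w=(x-x'-s^2b/2)/s$.

As a function of $(t',x')$, $\Psi$ is supported in a ball of radius $C\tau$. Its derivatives of order $l\le k$ in all variables are $O(\tau^{-4-l})$. By Poisson summation, the error in the Riemann sum of a function $\Psi_0\in C_c^l(\R^4)$, $l\ge5$, is at most $Ch^l\|\nabla^l\Psi_0\|_{L^1}$. So the sum and the integral $\int\Psi\dd t'\dd x'$ differ in $C^2$ by at most $C\tau^{-2}(h/\tau)^{k-2}$. This tends to $0$ by \eqref{nu}.

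In the integral we use the variables $(s,w)$. For small $s$, the relation $x'+\frac{s^2}2E_f(t-s,x')=x-sw$ defines $x'$ as a smooth function of $(t,x,s,w)$. The Jacobian is $|s|^3$ times a smooth function equal to $1$ at $s=0$. The integral becomes
\[
\vartheta^{-2}\iint\tau^{-1}\chi'(s/\tau)\,H(t,x,s,w)\,g_\pm^\alpha(w)\dd w\dd s ,
\]
where $H$ is smooth, independent of $h$, and $H(t,x,0,w)=a_\alpha(t,x)\phi(w)$. The integral of $\chi'$ is $1$ on $\R_-$ and $-1$ on $\R_+$. This expression therefore tends to $\vartheta^{-2}a_\alpha\la\phi,g_-^\alpha-g_+^\alpha\ra$ in $C^2$, which proves the first claim.

Since $\|D\|_{L^1}\le C\sum_jr_j\le C$, the second claim follows from Lemma~\ref{lem:norm}(3).
\end{proof}

To describe the interaction error, we define two weights. They vanish outside the cores, and on $U_j$ they are
\[
u=\vartheta r_jd_j^{-2},\qquad\tilde u=\vartheta r_jd_j^{-3}.
\]
There are at most $Ch^{-4}$ cores, and at most $h^{-3}$ of them meet a given time. Integrating over each core, we obtain
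\begin{equation}\label{u}
u\le Ch\tilde u,\qquad\int_Qu\le Ch^2,\qquad\sup_t\int_{\T^3}u^2\le Ch,\qquad\int_Q\tilde u^q\le Ch^{12-8q}.
\end{equation}
We also have
\begin{equation}\label{pot}
\sup_{t,x}\int_{\T^3}\frac{u(t,x')}{|x-x'|^2}\dd x'\le C_0\vartheta+Ch^2 .
\end{equation}
Indeed, $\int_{\R^3}r(r+|x'|)^{-2}|x-x'|^{-2}\dd x'$ is bounded by an absolute constant. This handles the boundedly many cores which meet the time $t$ within distance $2h$ of $x$. On each of the others $\int u\dd x'\le Ch^5$, and together they contribute at most $Ch^2$.

We say that a function $w$ on $Q$, depending on $h$, is \emph{tame} if
\[
|w|\le C_0u+o(1),\qquad|\partial_tw|\le C\tilde u+o(1).
\]

\begin{lemma}[Interaction error]\label{lem:inter}
The field $e$ and the moments of $\cF$ are tame. Moreover,
\begin{equation}\label{inter}
\int_Q\|\cF\|_{L^{6/5}(B)}\longrightarrow0,\qquad
\|e\,\theta\|_{L^1(Q\times B)}\le C_B(\|S\|_\star+\delta)+o(1).
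\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sums} and \eqref{bounds}, $|e|\le C_0u+C\tau$. We also have
\begin{equation}\label{dte}
\partial_te=\sigma\nabla\Delta^{-1}\la1,D\ra+\sum_j\chi_j\partial_t\widetilde E_j .
\end{equation}
The first term is $o(1)$ by Lemma~\ref{lem:remap}, since $\la1,\overline D\ra=0$. The second is at most $C\tilde u+C\tau|\log h|$. So $e$ is tame, and so are the moments of $ef$.

Next we estimate $W_j$ in its own core. There $\chi_j=1$ and $\ddot y_j=b_j+b_j'$. With $Z=E_f+e-\widetilde E_j$, the choice \eqref{fall} gives
\[
W_j=Z(t,x)-Z(t_j,x_j)+\widetilde E_j-E_j .
\]
By \eqref{sums}, \eqref{bounds} and \eqref{dte}, the first derivatives of $e-\widetilde E_j$ are $o(1)$ on $U_j$. Hence
\begin{equation}\label{Win}
|W_j|\le C_0d_j,\qquad|\partial_tW_j|\le C_0\qquad\text{on }U_j .
\end{equation}
On $U_j$, the moments of $W_j\chi_jF_j$ are thus bounded by $C_0u$, and their time derivatives by $C_0\tilde u$.

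On the rest of the support of $\chi_jF_j$ we have $h/(4A)\le d_j\le C\tau$. There $|E_f-\ddot y_j|\le C\tau$, $|E_j|\le Ch^2$ and $|\partial_tE_j|\le Ch$, so that
\begin{equation}\label{Wout}
|W_j|\le C(u+\tau),\qquad|\partial_tW_j|\le C\Big(1+\tilde u+\frac\tau h\mathbf 1_{|t-t_j|\le h}\Big).
\end{equation}
In this region the moments of $\chi_jF_j$ are $O(h^4d_j^{-3})$, and their time derivatives are $O(h^4d_j^{-4})$. At a given point, only boundedly many fluids with $|t-t_j|\le h$ are present, and outside its core each has moments $O(h)$. By \eqref{sums}, the moments of $\sum'W_j\chi_jF_j$ are at most $C\tau|\log h|(u+\tau)$. The sum of their time derivatives is at most
\[
C\tau|\log h|(1+\tilde u)+C\tau+C(u+\tau)|\log h|\le C\tilde u+o(1).
\]
This proves that the moments of $\cF$ are tame.

For the first part of \eqref{inter}, the term $ef$ is handled by \eqref{u}. Interpolation in \eqref{bounds} gives
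\[
\|F_j\|_{L^{6/5}(B)}\le Cr_j^{-1/3}(r_jd_j^{-3})^{5/6}\le Ch^2d_j^{-5/2},
\]
and this norm vanishes unless $d_j\le C\tau$. Consequently $\sum_j\int_Q\chi_j\|F_j\|_{L^{6/5}}$ and $\sup_Q\sum'\|F_j\|_{L^{6/5}}$ are both at most $Ch^{-2}\tau^{3/2}$. By \eqref{Win}, \eqref{Wout} and \eqref{u},
\[
\sum_j\int_Q|W_j|\chi_j\|F_j\|_{L^{6/5}}\le Ch^{-2}\tau^{3/2}\Big(\tau+\int_Qu\Big)\le Ch^{(1-5\nu)/2}\longrightarrow0 .
\]

Finally, $|e-E_j|\le|W_j|+C\tau$ on the support of $\chi_jF_j$. By the last estimate, $\sum_j\|(e-E_j)\chi_jF_j\|_{L^1}\to0$. By scaling and Proposition~\ref{prop:focus}(4),
\[
\|E_j\chi_jF_j\|_{L^1}\le r_j\|\cE^\alpha F^\alpha\|_{L^1}\le h^4a_\alpha(t_j,x_j)\,\cC(G_\alpha).
\]
We sum over $j$ and use \eqref{cost}.
\end{proof}

\subsection{Main result}
Iterating this perturbation removes the defect altogether.

\begin{theorem}[Approximation of subsolutions]\label{thm:main}
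Let $\sigma=\pm1$ and let $\bar f$ be a subsolution on $[0,T]$. Let $1\le p_0<9/8$, and let $\varepsilon:(0,T)\to(0,\infty)$ be continuous. There is a weak solution $f$ of \eqref{VP} with the following properties.
\begin{enumerate}
\item $f\in C([0,T];L^p(\T^3\times\R^3))$ for all $1\le p<9/8$, and $\rho_f\in L^q(Q)$ for all $1\le q<3/2$.
\item $f(0)=\bar f(0)$ and $f(T)=\bar f(T)$. The mass, momentum and energy of $f$ are constant on $[0,T]$.
\item $\|f(t)-\bar f(t)\|_{L^{p_0}}+\|E_f(t)-E_{\bar f}(t)\|_{L^2}\le\varepsilon(t)$ for $0<t<T$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Failure of weak--strong uniqueness]\label{cor:main}
Let $\sigma=\pm1$, and let $f_0\in C_c^\infty(\T^3\times B)$ be nonnegative with $\rho_{f_0}>0$. For every small enough $T>0$, there are uncountably many weak solutions on $[0,T]$ with initial datum $f_0$ which have the regularity stated in Theorem~\ref{thm:main}(1), conserve mass, momentum and energy, and satisfy
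\[
\cH(f(t))<\cH(f_0)\qquad\text{for all }t\in(0,T].
\]
The same holds with the opposite strict inequality. In both cases $f(T)$ is smooth and compactly supported.
\end{corollary}

These solutions differ from the classical one at every time in $(0,T]$. They can be continued as classical solutions after time $T$. Their field belongs to $L^q_tW^{1,q}_x$ for $1<q<3/2$, so it has a measure preserving flow in the sense of \cite{DL}, but $f$ is not transported by this flow. The corollary also shows that uniqueness is not restored by requiring conservation of energy together with the inequality $\cH(f(t))\le\cH(f_0)$.

\section{Proof of the main result}\label{sec:proof}
In the first two steps we keep the setting of Section~\ref{sec:scheme}. We put $f'=f+\theta+\theta_c$, where $\theta_c$ is given by Proposition~\ref{prop:corr}.

\medskip
\emph{\textbf{Step 1: $f'$ is a subsolution.}}
Let $w$ be tame, and let $\mathcal T$ be $\nabla\Delta^{-1}$ or $\mathcal R$. By \eqref{u}, $w\to0$ in $L^\infty_tL^2_x$ and $\partial_tw\to0$ in $L^1(Q)$. Together with \eqref{pot}, this gives
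\begin{equation}\label{T}
\|\mathcal Tw\|_{L^\infty}\le C_0\vartheta+o(1),\qquad\|\mathcal Tw\|_{W^{1,1}(Q)}\to0,\qquad\sup_t\Big|\int_{\T^3}w\Big|\to0 .
\end{equation}
Recall that $S$ and $\overline D$ satisfy \eqref{five}. By \eqref{newdefect} and Lemma~\ref{lem:remap}, $n_0=\la1,D\ra$ tends to $0$ in $C^2(\overline Q)$. By Lemmas~\ref{lem:remap} and~\ref{lem:inter}, $n_1$ and $n_2$ are tame.

It follows that $\rho_c$ and $j_c$ tend to $0$ in $C^1(\overline Q)$. As $E=E_f+e$ with $e$ tame, the functions
\[
\rho_cE-n_1+\nabla\Delta^{-1}\partial_tn_0\qquad\text{and}\qquad j_c\cdot E-n_2
\]
are tame. We apply \eqref{T} to them to control $\kappa$, $\Sigma$ and $\Gamma$. The vector $M$ in \eqref{lift} therefore satisfies
\begin{equation}\label{M}
\|M\|_{L^\infty}\le C_0\vartheta+o(1),\qquad\|M\|_{W^{1,1}(Q)}\to0 .
\end{equation}
If $\vartheta$ and then $h$ are small enough, $|\theta_c|\le f/2$. Since $\theta\ge0$, we get $f'\ge f/2$. So $f'$ is nonnegative and has positive density. By Proposition~\ref{prop:corr}, it is a subsolution, equal to $f$ for $t\notin J$.

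\medskip
\emph{\textbf{Step 2: Estimates for one iteration.}}
The new defect is
\[
\cV(f')=(S+\overline D)+(D-\overline D)+\dv_v\cF+\big(\partial_t+v\cdot\nabla_x+(E_f+e)\cdot\nabla_v\big)\theta_c .
\]
The last term tends to $0$ in $L^1$, by \eqref{M} and because $e\to0$ in $L^1$. By \eqref{Dbar} and Lemmas~\ref{lem:norm}, \ref{lem:remap} and~\ref{lem:inter},
\begin{equation}\label{it1}
\|\cV(f')\|_\star\le C_B\delta+o(1).
\end{equation}

At most $C(\tau/h)^4$ fluids are present at any point $(t,x)$, and at most $C\tau h^{-4}$ at any time. The bounds on the mass and the supremum of $F_j$ give $\iint F_j^p\le Cr_j^{3-2p}\le Ch^{12-8p}$. Thus, by \eqref{nu},
\[
\sup_t\iint\theta^p\le C\Big(\frac\tau h\Big)^{4(p-1)}\tau h^{-4}\,h^{12-8p}=Ch^{9-8p-\nu(4p-3)}\longrightarrow0 .
\]
Moreover $\rho_\theta\le C\tilde u+o(1)$ and $e$ is tame. With \eqref{u} and \eqref{M} we obtain
\begin{equation}\label{it2}
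\sup_t\big(\|f'-f\|_{L^p}+\|E_{f'}-E_f\|_{L^2}\big)+\|\rho_{f'}-\rho_f\|_{L^q(Q)}\le C_0\vartheta+o(1).
\end{equation}

For the nonlinear term, write
\[
E_{f'}f'-E_ff=e\,\theta+e\,(f+\theta_c)+E_f\,(\theta+\theta_c).
\]
The last two terms tend to $0$ in $L^1$. By \eqref{inter},
\begin{equation}\label{it3}
\|E_{f'}f'-E_ff\|_{L^1}\le C_B(\|\cV(f)\|_\star+\delta)+o(1).
\end{equation}

\medskip
\emph{\textbf{Step 3: Convergence.}}
Choose increasing sequences $p_m\to9/8$ and $q_m\to3/2$, with $p_1>p_0$ and $q_1>4/3$. Start from $f^1=\bar f$. Given $f^m$, let $f^{m+1}$ be the subsolution constructed above with $f=f^m$, $\delta=2^{-m}$, $p=p_m$ and $q=q_m$.

The interval $J=J_m$ is fixed before $\vartheta$ and $h$, while the right-hand side of \eqref{it2} can be made arbitrarily small by choosing $\vartheta$ and then $h$. We can therefore require that this right-hand side be at most $2^{-m}$, and also that
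\[
\|f^{m+1}(t)-f^m(t)\|_{L^{p_0}}+\|E_{f^{m+1}}(t)-E_{f^m}(t)\|_{L^2}\le2^{-m}\mathbf 1_{J_m}(t)\min_{J_m}\varepsilon .
\]
Here we have used that $\T^3\times B$ has finite measure. By \eqref{it1} and \eqref{it3}, we may further require
\[
\|\cV(f^{m+1})\|_\star\le C_B2^{-m},\qquad
\|E_{f^{m+1}}f^{m+1}-E_{f^m}f^m\|_{L^1}\le C_B\big(\|\cV(f^m)\|_\star+2^{-m}\big).
\]

Then $f^m$ converges to a nonnegative function $f$ in $C([0,T];L^p)$, for every $p<9/8$. The densities converge to $\rho_f$ in $L^q(Q)$ for every $q<3/2$, and the fields converge to $E_f$ in $C([0,T];L^2)$. The sequence $E_{f^m}f^m$ is Cauchy in $L^1$. Its limit is $E_ff$, since both factors converge almost everywhere along a subsequence.

Each $f^m$ satisfies \eqref{weak} up to an error bounded by $C_\varphi\|\cV(f^m)\|_\star$, which tends to $0$. Hence $f$ is a weak solution. The $f^m$ agree with $\bar f$ at times $0$ and $T$, and conserve mass, momentum and energy. These properties pass to the limit. Property (3) follows by summation, and Theorem~\ref{thm:main} is proved.

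\medskip
\emph{\textbf{Step 4: Proof of Corollary~\ref{cor:main}.}}
Let $f^{\mathrm{cl}}$ be the smooth local solution with datum $f_0$. Fix $x_0\in\T^3$. The set $O=\{v:f_0(x_0,v)>0\}$ is nonempty, open and bounded, and $\log f_0(x_0,\cdot)$ tends to $-\infty$ at its boundary. So this function is not the restriction to $O$ of a polynomial. By duality, there is $\zeta_0\in C_c^\infty(O)$ whose moments of degree at most $3$ vanish and such that $\int\zeta_0\log f_0(x_0,\cdot)\dd v<0$.

We multiply $\zeta_0$ by a nonnegative bump function concentrated near $x_0$. This gives $\zeta\in C_c^\infty(\{f_0>0\})$, with the same vanishing moments at every $x$, such that $\iint\zeta\log f_0<0$. For $|\lambda|\le1$, set
\[
\bar f_\lambda=f^{\mathrm{cl}}+\lambda t\,\zeta .
\]
Its density and field are those of $f^{\mathrm{cl}}$. Its defect is
\[
\lambda\big(\zeta+t\,v\cdot\nabla_x\zeta+t\,E_{f^{\mathrm{cl}}}\cdot\nabla_v\zeta\big),
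\]
which satisfies \eqref{five}. If $T$ is small, $\bar f_\lambda$ is thus a subsolution on $[0,T]$ for all $|\lambda|\le1$, and it is positive on the support of $\zeta$. By continuity, after reducing $T$, there is $c>0$ such that
\[
\frac{\mathrm d}{\mathrm d\lambda}\cH(\bar f_\lambda(t))=t\iint\zeta\log\bar f_\lambda(t)\le-ct .
\]
For $\lambda>0$ we deduce that $\cH(\bar f_\lambda(t))\le\cH(f_0)-c\lambda t$.

Fix $p_0\in(1,9/8)$. The functional $\cH$ is uniformly continuous on bounded sets of nonnegative functions in $L^{p_0}(\T^3\times B)$. For a suitable function $\varepsilon$, Theorem~\ref{thm:main} therefore gives a weak solution $f_\lambda$ with datum $f_0$ and
\[
\cH(f_\lambda(t))\le\cH(f_0)-\tfrac12c\lambda t,\qquad0\le t\le T .
\]
These solutions are distinct, because $f_\lambda(T)=f^{\mathrm{cl}}(T)+\lambda T\zeta$. Negative values of $\lambda$ give the opposite inequality. \qed

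\section{An example: two streams}\label{sec:example}
The departure from the classical solution need not be small. Let $\mu_0,\mu_1\in C_c^\infty(B)$ be probability densities with the same momentum and kinetic energy. Both are homogeneous equilibria of \eqref{VP}. For any $T>0$, the function
\[
\bar f(t,x,v)=(1-t/T)\,\mu_0(v)+(t/T)\,\mu_1(v)
\]
has zero field and defect $(\mu_1-\mu_0)/T$, so it is a subsolution. Theorem~\ref{thm:main} provides an energy conserving weak solution, defined for all $t\in\R$, which equals $\mu_0$ for $t\le0$ and $\mu_1$ for $t\ge T$. Its field energy can be kept as small as we wish at all times.

For instance, let $\omega$ be a smooth, compactly supported, radially nonincreasing probability density, and take
\begin{gather*}
\mu_0(v)=\tfrac12\big(\omega(v-v_0)+\omega(v+v_0)\big),\qquad\mu_1(v)=\lambda^{-3}\omega(v/\lambda),\\
\lambda^2=1+|v_0|^2\Big/\!\int|v|^2\omega\dd v .
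\end{gather*}
Then two opposite streams merge into one hotter isotropic population in an arbitrarily short time. If we exchange $\mu_0$ and $\mu_1$, the isotropic equilibrium splits spontaneously into two streams.

\section{Appendix}
We prove Proposition~\ref{prop:focus}. The solution of \eqref{VPR} is global and smooth \cite{Pfaffelmoser}. We treat $t\ge0$; negative times follow by time reversal.

Let $n=k+1$, define $\beta$ by $(2n+4)\beta=1/4$, and write $\la t\ra=1+t$. The function $\gamma(t,y,v)=F(t,y+tv,v)$ solves
\begin{equation}\label{gamma}
\partial_t\gamma+\cE(t,y+tv)\cdot(\nabla_v-t\nabla_y)\gamma=0 .
\end{equation}
We work on the maximal interval on which
\begin{equation}\label{boot}
\|\nabla_x^l\cE(t)\|_{L^\infty}\le\vartheta^{1/2}\la t\ra^{-2-l+\beta},\qquad0\le l\le n .
\end{equation}
It is nontrivial for small $\vartheta$. On this interval, velocities change by at most $C\vartheta^{1/2}$, and $|y|\le C\la t\ra^\beta$ on the support of $\gamma$.

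Set
\[
N(t)=\max_{|a|+|c|\le n}\la t\ra^{-2\beta|c|}\|\partial_y^a\partial_v^c\gamma(t)\|_{L^\infty}.
\]
Apply $\partial_y^a\partial_v^c$ to \eqref{gamma}, and consider the terms in which derivatives $\partial_y^{a'}\partial_v^{c'}$, with $(a',c')\ne0$, fall on the field. They are bounded by
\[
C\vartheta^{1/2}N(t)\la t\ra^{2\beta(|c|-|c'|)}\Big(\la t\ra^{-2-|a'|+3\beta}+\la t\ra^{-1-|a'|+\beta}\Big)
\le C\vartheta^{1/2}N(t)\la t\ra^{2\beta|c|-1-\beta}.
\]
Integration along characteristics and Gronwall's lemma give $N\le C\vartheta$.

Let $g_t(v)=\int\gamma\dd y=\int F\dd x$. Then
\begin{equation}\label{dtg}
\partial_tg_t=-\dv_v\int\cE(t,y+tv)\,\gamma(t,y,v)\dd y .
\end{equation}
For $t\ge1$, a change of variables gives
\[
m_t^\phi(w):=t^3\la\phi,F\ra(t,tw)=\int\phi(w-y/t)\,\gamma(t,y,w-y/t)\dd y .
\]
These functions of $w$ are supported in a fixed ball. From the bounds on $N$ and on the support of $\gamma$, we obtain
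\begin{gather}
\|m_t^\phi\|_{C^n}+\|g_t\|_{C^n}\le C\vartheta t^{1/4},\notag\\
\|m_t^\phi-\phi g_t\|_{C^{n-1}}+t\|\partial_tg_t\|_{C^{n-1}}\le C\vartheta t^{-3/4}.\label{rate}
\end{gather}
By interpolation, $m_t^\phi-\phi g_t$ is $O(\vartheta t^{-1/4})$ in $C^{n-1,1/2}$, and so is $g_{t'}-g_t$ for $t\le t'\le2t$. Summing over dyadic times gives $\|m_t^\phi\|_{C^{n-1,1/2}}\le C\vartheta$.

Now $t^2\cE(t,t\,\cdot)=\sigma K*m_t^1$, so the Schauder estimates yield
\begin{equation}\label{closed}
\|\nabla_x^l\cE(t)\|_{L^\infty}\le C\vartheta\la t\ra^{-2-l},\qquad0\le l\le n .
\end{equation}
For $t\le1$ this follows directly from $N\le C\vartheta$. For small $\vartheta$, \eqref{closed} improves \eqref{boot}. All the estimates therefore hold for every $t\ge0$, and (1) follows.

We have also obtained the bounds on the moments in (2), for derivatives in $x$. For the time derivative we use
\begin{equation}\label{mom}
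\partial_t\la\phi,F\ra=-\dv_x\la v\phi,F\ra+\cE\cdot\la\nabla\phi,F\ra .
\end{equation}
When $|x|\le C\la t\ra$, the bounds on $\cE$ follow from \eqref{closed} and from $\partial_t\cE=\sigma K*\partial_t\rho_F$. For larger $|x|$, we write $\partial_t\rho_F=-\dv\la v,F\ra$ and put the derivative on $K$. This proves (2).

By \eqref{rate}, $g_t$ converges in $C^k$ to some $g_+$, and $\|m_t^\phi-\phi g_+\|_{C^k}\le Ct^{-3/4}$. This is (3) for derivatives in $x$. The functions $t^{-3}(\phi g_+)(x/t)$ solve \eqref{mom} without its last term. By (2), that term is $O(t^{-5})$ and its first derivatives are $O(t^{-6})$. Subtracting the two equations gives (3) for one, and then two, time derivatives.

The field energy of $F$ tends to $0$ as $t\to\pm\infty$. By conservation of mass, momentum and energy, $g_--g_+$ satisfies \eqref{five}. By \eqref{dtg} and \eqref{closed},
\[
\|\partial_tg_t\|_{L^\infty}+\|\cE F(t)\|_{L^1}\le C\vartheta^2(1+|t|)^{-7/4}.
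\]
As $\vartheta\to0$, equation \eqref{gamma} shows that $\gamma/\vartheta\to G$ in $C^{n-1}$, locally uniformly in time. Hence $\cE/\vartheta$ converges in $C^1_x$, locally uniformly in time, to the field of $G(x-tv,v)$. We integrate \eqref{dtg} over $t\in\R$ and use dominated convergence and \eqref{line}. This gives $\vartheta^{-2}(g_--g_+)\to\dv P_G$ uniformly. In the same way,
\[
\limsup_{\vartheta\to0}\vartheta^{-2}\|\cE F\|_{L^1(\R^7)}\le\tfrac14\cC(G).
\]
This proves (4), the case $G=0$ being trivial. \qed

\begin{thebibliography}{99}

\bibitem{ACF} L. Ambrosio, M. Colombo and A. Figalli. On the Lagrangian structure of transport equations: the Vlasov--Poisson system. \emph{Duke Math. J.} 166, 2017.

\bibitem{Arsenev} A. A. Arsenev. Existence in the large of a weak solution of Vlasov's system of equations. \emph{Zh. Vychisl. Mat. Mat. Fiz.} 15, 1975.

\bibitem{BCH} M. Badsi, N. Crouseilles and D. Han-Kwan. Convergence of a multi-fluid scheme for the Vlasov--Poisson system. arXiv:2609.18810, 2026.

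\bibitem{BEH} A. Baradat, L. Ertzbischoff and D. Han-Kwan. Multiphasic formulation of Vlasov equations and applications. arXiv:2609.12659, 2026.

\bibitem{BBN} C. Bardos, N. Besse and T. T. Nguyen. Onsager-type conjecture and renormalized solutions for the relativistic Vlasov--Maxwell system. \emph{Quart. Appl. Math.} 78, 2020.

\bibitem{BD} C. Bardos and P. Degond. Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2, 1985.

\bibitem{BR} J. Batt and G. Rein. Global classical solutions of the periodic Vlasov--Poisson system in three dimensions. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 313, 1991.

\bibitem{BCDL} E. Bru\`e, M. Colombo and C. De Lellis. Positive solutions of transport equations and classical nonuniqueness of characteristic curves. \emph{Arch. Ration. Mech. Anal.} 240, 2021.

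\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. Preprint, 2024.

\bibitem{CISS} G. Crippa, M. Inversi, C. Saffirio and G. Stefani. Existence and stability of weak solutions of the Vlasov--Poisson system in localised Yudovich spaces. \emph{Nonlinearity} 37, 2024.

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr. Dissipative continuous Euler flows. \emph{Invent. Math.} 193, 2013.

\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98, 1989.

\bibitem{Eyink} G. L. Eyink. Cascades and dissipative anomalies in nearly collisionless plasma turbulence. \emph{Phys. Rev. X} 8, 2018.

\bibitem{Galdi} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition, Springer, 2011.

\bibitem{Hauray} M. Hauray. Mean field limit for the one dimensional Vlasov--Poisson equation. arXiv:1309.2531, 2013.

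\bibitem{HM} T. Holding and E. Miot. Uniqueness and stability for the Vlasov--Poisson system with spatial density in Orlicz spaces. arXiv:1703.03046, 2017.

\bibitem{HWX} F. Huang, J. Wu and H. Xiong. Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system. arXiv:2612.09784, 2026.

\bibitem{Iacobelli} M. Iacobelli. Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation. arXiv:2610.31629, 2026.

\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer. On the asymptotic behavior of solutions to the Vlasov--Poisson system. \emph{Int. Math. Res. Not.}, 2022.

\bibitem{LS} L. Lafleche and C. Saffirio. Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations. \emph{Anal. PDE} 16, 2023.

\bibitem{Li} X. Li. Sharp nonuniqueness for the Vlasov--Navier--Stokes system. arXiv:2611.18554, 2026.

\bibitem{LP} P.-L. Lions and B. Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} 105, 1991.

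\bibitem{Loeper} G. Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86, 2006.

\bibitem{MMZ} A. J. Majda, G. Majda and Y. Zheng. Concentrations in the one-dimensional Vlasov--Poisson equations, I. \emph{Phys. D} 74, 1994.

\bibitem{Miot} E. Miot. A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem{MS} S. Modena and L. Sz\'ekelyhidi Jr. Non-uniqueness for the transport equation with Sobolev vector fields. \emph{Ann. PDE} 4, 2018.

\bibitem{Nguyen} Q.-H. Nguyen. Local well-posedness for Vlasov--Poisson with $L^{d+}$ initial density and fractional velocity regularity. arXiv:2607.24400, 2026.

\bibitem{Pfaffelmoser} K. Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95, 1992.

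\end{thebibliography}

\end{document}
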